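\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbf{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ud}{\dot U}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Formation of Singularities for Three-Dimensional\\ Incompressible Isotropic Elastic Materials}

\vspace{.2in}
{\bf Abstract}
\begin{quote}
Finite time breakdown is proved for three dimensional incompressible isotropic elastodynamics. For every strain energy which is not of Mooney--Rivlin form near the identity, an open set of smooth finite energy data on $\R^3$ leads to a shock. This set contains compactly supported data of arbitrarily small amplitude, and no symmetry is assumed. The smallness hypothesis in the known global existence theorems therefore cannot be dropped. For every Mooney--Rivlin material except the neo-Hookean one, a singularity of a different kind is constructed inside a bounded body with analytic boundary data. The proof of shock formation uses anisotropic energy estimates, singular integral bounds for the pressure, and a hodograph transformation.
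\end{quote}
\end{center}

\section{Introduction}

The subject of this paper is the breakdown of smooth motions of a three dimensional incompressible isotropic elastic material. Motions which begin close to rest, in a weighted Sobolev norm of high order, stay smooth for all time. Kessenich \cite{K} showed that this remains true in the presence of a Newtonian viscosity, with bounds that do not depend on the viscosity. One would like to know whether the smallness is required by the equations or only by the method.

The main theorem shows that the equations require it. If the strain energy is not of Mooney--Rivlin form near the identity, then an open set of smooth data produces a shock in the inviscid equations. The velocity and the deformation gradient stay bounded in $C^{1/3}$, while the vorticity grows like $(T_*-t)^{-1}$. The data may be compactly supported, and the strain may be arbitrarily small. Ellipticity is assumed only at the identity, as in \cite{K}. The theorem applies, for instance, to the Gent, Fung, Arruda--Boyce and Varga materials.

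Plane shear waves in a Mooney--Rivlin material obey linear equations \cite{BH} and do not steepen. A second theorem shows that these materials form singularities nonetheless, with the possible exception of the neo-Hookean one. Here the velocity and the strain themselves become infinite. This result is weaker than the first, since it concerns one motion of a bounded body which is driven smoothly at its boundary. We do not settle the Cauchy problem for Mooney--Rivlin materials, the neo-Hookean case, or the question of blow up at a fixed positive viscosity.

Global existence for small data is due to Ebin \cite{E} for neo-Hookean materials and to Sideris and Thomases \cite{ST1,ST2} for general isotropic ones. The viscous Hookean case was revisited by Jonov, Kessenich and Sideris \cite{JKS}. In two dimensions the Hookean problem was solved by Lei \cite{L} and Wang \cite{W}, and uniformly in the viscosity by Cai, Lei, Lin and Masmoudi \cite{CLLM}. Zhang and Zhou \cite{ZZ} reduced the smallness in the Hookean case to a critical Besov norm.

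For compressible materials, John proved blow up of plane and radial waves \cite{J1,J2}, and Tahvildar-Zadeh treated large data \cite{TZ}; see also An, Chen and Yin \cite{ACY}. Incompressibility removes the pressure waves on which these examples are built. Plane shear waves can still break \cite{Chu,Col}, and shear shocks have been observed in gels \cite{Cat}. However, a plane wave has infinite energy, and since the pressure acts instantaneously, no domain of dependence argument allows it to be cut off. We know of no earlier example of a smooth finite energy solution of the unforced incompressible equations on $\R^3$ which breaks down.

Shock formation without symmetry was established for wave equations and compressible fluids by Alinhac \cite{A}, Christodoulou \cite{C}, Luk and Speck \cite{LS}, and Buckmaster, Shkoller and Vicol \cite{BSV}; see \cite{KWYY} for recent progress. These equations are local, and the shock forms in the fastest wave. Our system is nonlocal, the breaking wave may be the slower of two shear waves, and the two shear speeds coincide at rest. We take the self-similar scales and the Burgers profile from \cite{BSV,CGM}. That a nonlocal term can be subcritical at these scales was used for scalar equations on the line by Yang \cite{Y} and by Oh and Pasqualotto \cite{OP}. Separating one wave from the transversal ones goes back to \cite{J1}, and normalizing coordinates on the last time slice is an idea from \cite{CK}. Two further devices handle the present system. A vector potential for the acceleration shows that the nonlocal terms enter only through derivatives tangent to the wave front. The transversal waves are estimated after many time differentiations, where a crude energy inequality is enough, and the result is then integrated in time.

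The paper proceeds as follows. After the equations are put in symmetric form and the theorems are stated, a genuinely nonlinear shear wave is found and the data are built from it. Coordinates adapted to the front are introduced, and the pressure is bounded in them. Under a bootstrap assumption we prove a top order energy estimate and bound the transversal waves. What remains is a Burgers equation with a subcritical force, whose analysis closes the bootstrap. The last section treats Mooney--Rivlin materials.

\section{Derivation of Equations}

Let $x(t,X)$ be the position of the material point $X$. The velocity $v$ and the deformation gradient $F=\p x/\p X$ are regarded as functions of $(t,x)$. The density is one and $\det F=1$, so that $\p_{x_j}F_{jl}=0$. Repeated indices are summed. The strain energy of an isotropic objective material has the form
$$W(F)=\bar W(I_1,I_2),\qquad I_1=|F|^2,\quad I_2=|\cof F|^2 .$$
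We assume throughout that $\bar W$ is smooth near $(3,3)$ and that
\begin{equation}\label{LH}
c_0^2\equiv 2(\bar W_{I_1}+\bar W_{I_2})(3,3)>0,
\end{equation}
which is the Legendre--Hadamard condition at the identity. The material is of \emph{Mooney--Rivlin form} if, for $\det F=1$,
\begin{equation}\label{MR}
W=\tfrac12(aI_1+bI_2)+\text{const},
\end{equation}
and it is \emph{neo-Hookean} if in addition $b=0$. With $\sigma(F)=DW(F)F^T-DW(I)$, the equations of motion are
\begin{equation}\label{eq}
\begin{gathered}
\p_tF+v\cdot\nabla F=\nabla v\,F,\qquad \nabla\cdot v=0,\\
\p_tv+v\cdot\nabla v+\nabla p=\nabla\cdot\sigma(F)+\nu\Delta v .
\end{gathered}
\end{equation}
This is the system of \cite{K}, written for $F$ instead of $F^{-1}$. Unless stated otherwise, $\nu=0$.

Adding a function of $\det F$ to $W$ does not change (\ref{eq}). By isotropy,
$$D^2W(I)[Y,Y]=c_0^2|Y|^2+b_1\tr Y^2+b_2(\tr Y)^2$$
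for some $b_1,b_2$. We add $b_1(\det F-1)+b_3(\det F-1)^2$ with $b_3$ large. Then $D^2W$ is positive definite on a neighborhood $\mathcal O$ of $I$ in $\R^{3\times3}$. For $U=(v,F)$ and $n\in\R^3$ define
$$A(U,n)(\hat v,\hat F)=(v\cdot n)(\hat v,\hat F)-\big((D^2W(F)\hat F)F^Tn,\ \hat v\otimes F^Tn\big).$$
The system becomes
\begin{equation}\label{sym}
\p_tU+A(U,\nabla)U+(\nabla p,0)=0,\qquad\nabla\cdot v=0,
\end{equation}
and $A(U,n)$ is self-adjoint in the inner product given by $S(U)=\mathrm{diag}(I,D^2W(F))$.

Put $\Sigma(U)=v\otimes v-\sigma(F)$. The divergence and the curl of the momentum equation give
\begin{equation}\label{pot}
p=-\Delta^{-1}\nabla\cdot\nabla\cdot\Sigma,\qquad \p_tv=\curl\Psi,\qquad\Psi=\Delta^{-1}\curl\nabla\cdot\Sigma .
\end{equation}
We write $\Pi=(p,\Psi)=\cR\Sigma(U)$. The entries of $\cR$ are linear combinations of the operators $\p_{x_i}\p_{x_j}\Delta^{-1}$.

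\section{Notation and Preliminaries}

We write $x=(x_1,x')$. A smooth nonincreasing cutoff $\chi$ is fixed, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and $\chi(x)$ means $\chi(|x|)$.

The proof uses a background state $\bar U$, two large integers $m,K$, and three small numbers $\kappa,\tau_0,\eps$. They are chosen in this order, each depending on the preceding ones, and $k=2K$. The letter $C_0$ denotes constants which depend only on $W$ and $\bar U$. The constants $C$, and those implied by $\lesssim$ and $O(\cdot)$, may also depend on $m,K,\kappa$. A quantity is $o(1)$ if it tends to zero with $\eps$ when the other parameters are fixed.

For a multi-index $\alpha=(\alpha_0,\dots,\alpha_3)$, where $\alpha_0$ counts time derivatives, set
\begin{equation}\label{wt}
[\alpha]=\alpha_0+\tfrac32\alpha_1+\tfrac12(\alpha_2+\alpha_3),\qquad
\omega(\alpha)=[\alpha]+4\kappa|\alpha|-2\kappa\alpha_1 .
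\end{equation}
At a time $\tau$ before the shock, the expected size of $\p^\alpha U$ is $\tau^{1/2-[\alpha]}$. Unit vectors and unit multi-indices are both denoted by $e_j$.

\section{Spaces and Statement of Main Theorems}

Let $H^\infty=\bigcap_sH^s(\R^3)$. A datum $U_0=(v_0,F_0)$ is \emph{admissible} if $v_0$ and $F_0-I$ belong to $H^\infty$, $\nabla\cdot v_0=0$, $F_0$ takes values in $\mathcal O$, and $F_0=Dx_0\circ x_0^{-1}$ for a volume preserving diffeomorphism $x_0$.

The pressure drops out of the $H^s$ energy estimates for (\ref{sym}), so the usual local theory of symmetric hyperbolic systems applies (see \cite{M,Sch}). An admissible datum has a unique solution with $(v,F-I)\in C^\infty([0,T_*);H^\infty)$, and $U(t)$ stays admissible. If the maximal time $T_*$ is finite, then either $F$ leaves every compact subset of $\mathcal O$ or $\|\nabla U(t)\|_{L^\infty}$ is unbounded.

\begin{theorem}\label{main}
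Assume (\ref{LH}), and suppose that $W$ is not of Mooney--Rivlin form on any neighborhood of the identity. For every $\eta>0$ there are an integer $k_0$ and a set $\mathcal U$ of admissible data, relatively open in the $H^{k_0}$ topology, with the following properties.

The set $\mathcal U$ contains a datum for which $v_0=0$ and $x_0(X)=X$ outside the ball of radius $\eta$. For every datum in $\mathcal U$, the solution of (\ref{eq}) with $\nu=0$ has $T_*<\eta$, and for $0\le t<T_*$
\begin{gather}
\|(v,F-I)(t)\|_{L^\infty}\le\eta,\qquad \|U(t)\|_{C^{1/3}}\le C',\label{m1}\\
\|\curl v(t)\|_{L^\infty}\ge\frac1{C'(T_*-t)},\qquad \|\nabla U(t)\|_{L^\infty}\le\frac{C'}{T_*-t},\label{m2}
\end{gather}
where $C'$ does not depend on $t$.
\end{theorem}

We remark that the viscous solutions with the same data converge to $U$ on compact subintervals of $[0,T_*)$ as $\nu\to0$, by the usual energy argument. Their gradients therefore have no bound on $[0,\eta]$ which is independent of $\nu$, and the uniform estimates of \cite{K} fail for these data.

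\begin{theorem}\label{second}
Let $W$ be given by (\ref{MR}) for all $F$, with $a+b>0$ and $b\ne0$. There are a closed solid torus $\mathcal T$, a time $T_*>0$, and a one-to-one volume preserving motion $x(t,X)$ on $[0,T_*)\times\mathcal T$ which solves (\ref{eq}) with $\nu=0$ and satisfies
$$\frac1{C'(T_*-t)}\le\max_{\mathcal T}|v|,\ \max_{\mathcal T}|F|\le\frac{C'}{T_*-t}.$$
The motion and the pressure are real analytic on $[0,T_*]\times\mathcal T$, except at the points of the central circle of $\mathcal T$ at time $T_*$. In particular, the displacement and the traction on the boundary are analytic up to and including $t=T_*$.
\end{theorem}

Theorem \ref{main} is proved in sections 5--9, and Theorem \ref{second} in section 10.

\section{Genuine Nonlinearity and the Initial Data}

Let $P_n$ be the orthogonal projection onto $\{(\hat v,\hat F):\hat v\cdot n=0\}$. It commutes with $S$, so
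$$M(U,n)=P_nA(U,n)P_n$$
is $S$-self-adjoint. The eigenvalues of $M$ are $0$, $v\cdot n$, and $v\cdot n\pm\sqrt{\mu_i}$, where $\mu_1,\mu_2$ are the eigenvalues of the quadratic form
\begin{equation}\label{ac}
e\mapsto\frac{d^2}{ds^2}\Big|_{s=0}W\big((I+s\,e\otimes n)F\big),\qquad e\perp n .
\end{equation}
If $e$ is a unit eigenvector for $\mu$, then $(-\sqrt\mu\,e,\ e\otimes F^Tn)$ is an eigenvector of $M$ for $v\cdot n+\sqrt\mu$. The vector $F^Tn$ is constant along the line in (\ref{ac}). Hence, when $\mu$ is simple, its derivative along this eigenvector is the third derivative in $s$ of the same function. The next lemma is a local form of a theorem of Scott and Hayes \cite{SH}, with simplicity of the eigenvalue added.

\begin{lemma}\label{gn}
Under the hypothesis of Theorem \ref{main} there are positive symmetric matrices $F_*$ with $\det F_*=1$, arbitrarily close to $I$, with the following property. For $n=e_1$ the form (\ref{ac}) has a simple eigenvalue $\mu$ with eigenvector $e_2$, and
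$$\frac{d^3}{ds^3}\Big|_{s=0}W\big((I+s\,e_2\otimes e_1)F_*\big)\ne0 .$$
\end{lemma}

\begin{proof}
Let $\beta_i$ be the eigenvalues of $FF^T$. The triples $\beta_1>\beta_2>\beta_3$ with product one and $|\log\beta|$ less than a given number are mapped by $(I_1,I_2)$ onto a connected open set. If the Hessian of $\bar W$ vanished on this set, $W$ would have the form (\ref{MR}) near $I$. So it is nonzero at some such triple. A nonzero quadratic form on $\R^2$ cannot vanish on all three vectors $(1,\beta_i)$. After relabeling, it is nonzero on $(1,\beta_3)$.

For $F=\mathrm{diag}(F',\sqrt{\beta_3})$ with $\det F=1$ we have $I_1=|F'|^2+\beta_3$ and $I_2=\beta_3|F'|^2+\beta_3^{-1}$. Thus $W=\psi(|F'|^2)$ with $\psi''(\beta_1+\beta_2)\neq0$. Let $F'$ be positive symmetric with eigenvalues $\sqrt{\beta_1},\sqrt{\beta_2}$ and axes turned through an angle $\phi$. The entries of $F'^2$ are
$$b_{11}=\tfrac12(\beta_1+\beta_2)+\tfrac12(\beta_1-\beta_2)\cos2\phi,\qquad b_{12}=\tfrac12(\beta_1-\beta_2)\sin2\phi .$$
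By reflection in $x_3$, the eigenvectors of (\ref{ac}) are $e_2$ and $e_3$. The shear with $e=e_2$ adds $2sb_{12}+s^2b_{11}$ to $|F'|^2$. The shear with $e=e_3$ adds $s^2(b_{11},\beta_3^{-1})$ to $(I_1,I_2)$. The two eigenvalues are therefore
$$2\psi'b_{11}+4\psi''b_{12}^2\qquad\text{and}\qquad 2\bar W_{I_1}b_{11}+2\bar W_{I_2}\beta_3^{-1},$$
and their difference has a nonzero $\cos4\phi$ term. The third derivative is $12\psi''b_{11}b_{12}+8\psi'''b_{12}^3$, which has a simple zero at $\phi=0$. Both trigonometric polynomials are nontrivial, and we choose $\phi$ at which neither vanishes.
\end{proof}

For $F$ near $F_*$ and $n$ near $e_1$, put $\lambda(U,n)=v\cdot n+\sqrt{\mu(F,n)}$. Let $r(U,n)$ be the corresponding eigenvector, normalized by $\lambda_Ur=1$.

\vspace{.1in}\noindent\textit{The Background.}
Let $d=|F_*-I|$ be small. Let $\bar x$ be the time one flow of a compactly supported divergence free field, of size at most a fixed multiple of $d$ in $C^1$, which equals $(\log F_*)x$ for $|x|\le10$. Then $\bar F=D\bar x\circ\bar x^{-1}$ equals $F_*$ for $|x|\le5$. The speeds $\sqrt{\mu_i(\bar F,e_1)}$ lie within $C_1d$ of $c_0$ everywhere, with $C_1$ independent of $d$. Put
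$$\bar v=\tfrac12\beta\curl\big(\chi(x)\,e_1\wedge x\big),\qquad\beta=\pm3C_1d,$$
with the plus sign if $\mu$ is the larger of $\mu_1,\mu_2$ at $F_*$, and the minus sign otherwise. Then $\bar v_1/\beta=\chi+\chi'|x'|^2/(2|x|)\le1$. The state $\bar U=(\bar v,\bar F)$ equals $U_*=(\beta e_1,F_*)$ for $|x|\le1$. With $\lambda_*=\lambda(U_*,e_1)$, the choice of $\beta$ gives two properties.
\begin{itemize}
\item[(B1)] For $|x|\le5$, $\lambda$ is a simple eigenvalue of $M(\bar U(x),e_1)$, and none of the other eigenvalues equals $\lambda_*$.
\item[(B2)] For $|x|\ge2$, no eigenvalue of $M(\bar U(x),e_1)$ equals $\lambda_*$.
\end{itemize}
Property (B2) makes the crossing of the shear speeds at $F=I$ harmless. We use the dilated state $U_b(x)=\bar U(\eps x)$, and we write $y'=\eps x'$.

\vspace{.1in}\noindent\textit{The Pulse.}
Let $U_*+\cC(s)$, with $\cC(0)=0$, be the integral curve of $r(\cdot,e_1)$. Along it $\lambda=\lambda_*+s$, and by the reflection symmetry
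$$\cC(s)=\big(\vartheta(s)e_2,\ \gamma(s)(e_2\otimes e_1)F_*\big).$$
Define $u(x_1,y')$, $G_0$ and $s_0$ by
\begin{equation}\label{prof}
x_1=-(\tau_0+|y'|^2)u-\tfrac13u^3,\quad G_0=\tau_0+u^2+|y'|^2,\quad s_0=u\,\chi\Big(\frac{G_0}{L\tau_0}\Big).
\end{equation}
Then $\p_{x_1}u=-1/G_0$. We fix $L\ge4$ so large that $|\p_{x_1}s_0|\le1/(4\tau_0)$ where $G_0\ge L\tau_0$. Note that $\tau_0^{-1/2}s_0$ is a fixed test function of $(x_1/\tau_0^{3/2},y'/\tau_0^{1/2})$. We shall consider all admissible data with
\begin{equation}\label{data}
\|U_0-U_b-\cC(s_0)\|_{H^{2k}(dx_1dy')}<\eps^{1/4}.
\end{equation}

\begin{lemma}\label{exist}
For small $\eps$, some admissible datum with compactly supported $v_0$ and $x_0-\mathrm{id}$ satisfies (\ref{data}).
\end{lemma}

\begin{proof}
Let $\Theta_1$ be the primitive of $\vartheta(s_0)$ in $x_1$, and $\Theta_2$ the second primitive of $\gamma(s_0)$, both vanishing near $x_1=-\infty$. The fields
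$$\zeta^j=(-\p_{x_2},\p_{x_1},0)\big[\chi(4\eps x_1)\Theta_j(x_1,\eps x')\big]$$
are divergence free and supported where $U_b=U_*$. Take $v_0=\bar v(\eps x)+\zeta^1$ and $x_0(X)=\Phi(\eps^{-1}\bar x(\eps X))$, where $\Phi$ is the time one flow of $\zeta^2$.

In this proof $O(\eps)$ refers to every $C^j$ norm in $(x_1,y')$, with $\tau_0$ fixed. Since $\Theta_1$ is bounded and $\Theta_2$ grows at most linearly,
$$\zeta^1=\vartheta(s_0)e_2+O(\eps),\qquad\nabla_x\zeta^2=\gamma(s_0)e_2\otimes e_1+O(\eps).$$
In the variables $(x_1,y')$ the flow is generated by $(\zeta^2_1,\eps\zeta^2_2,0)$. This field is bounded in $C^j$, and it is $O(\eps)$ on bounded sets. The linearized flow equation now gives $D\Phi\circ\Phi^{-1}=I+\gamma(s_0)e_2\otimes e_1+O(\eps)$. The errors are supported in a set of measure $O(\eps^{-1})$, so the left side of (\ref{data}) is $O(\eps^{1/2})$.
\end{proof}

\section{Adapted Coordinates and Bound for the Pressure}

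A \emph{frame} consists of a number $c$ and a polynomial $h_0(y')$ of degree at most two with $h_0(0)=0$, subject to
\begin{equation}\label{frame}
|c-\lambda_*|+|\nabla^2h_0|+\tau_0^{-1/2}|\nabla h_0(0)|\le\tau_0^{1/2-\kappa}.
\end{equation}
We call the frame \emph{sharp} if the left side is $O(\tau_0^{1/2})$. Put $h=\chi h_0$ and
$$y_1=x_1-ct-h(y'),\qquad y'=\eps x',\qquad n=(1,-\eps\nabla h).$$
From now on $\p_0,\dots,\p_3$ and $\p^\alpha$ are derivatives in $(t,y)$, and $\nabla'=(0,\p_2,\p_3)$. Norms are taken with respect to $dy=\eps^2dx$, and $\|\cdot\|$ is the $L^2$ norm. The derivatives in (\ref{sym}) become $\p_0-c\p_1$ and $\nabla_x=n\p_1+\eps\nabla'$.

The constraint and (\ref{pot}) give
$$n\cdot\p_1v=-\eps\nabla'\cdot v,\qquad n\cdot(\p_0-c\p_1)v=\eps\,n\cdot(\nabla'\wedge\Psi).$$
Thus $(I-P_n)\p_1U$ and $(I-P_n)\p_0U$ contain only tangential derivatives. Since $P_n$ annihilates $(n\p_1p,0)$, applying $P_n$ to (\ref{sym}) yields
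\begin{equation}\label{oned}
\p_0U+B\p_1U=\eps E,\qquad B=M(U,n)-c .
\end{equation}
Here $E$ is linear in $\nabla'U$ and $\nabla'\Pi$, with coefficients smooth in $(U,n)$.

As in \cite{K}, a dot marks a perturbation:
$$\Ud=U-U_b,\qquad\dot\Pi=\Pi-\Pi_b=\cR\big(\Sigma(U)-\Sigma(U_b)\big),\qquad \Pi_b=\cR\Sigma(U_b).$$
Both $U_b-(0,I)$ and $\Pi_b$ are fixed $H^\infty$ functions of $\eps x$. All derivatives $\p^\alpha$ of $U_b$, $\Pi_b$ and $n$ are therefore bounded, and
\begin{equation}\label{bg}
\|\p^\alpha(\p_0,\p_1,\eps\nabla')(U_b,\Pi_b)\|\lesssim\eps^{1/2}.
\end{equation}

\begin{lemma}\label{pressure}
For $1<\ell<\infty$, uniformly in $\eps$ and the frame,
\begin{equation}\label{cz}
\|\p^\alpha\cR g\|_{L^\ell}\le C_{\ell,\alpha}\sum_{\beta\le\alpha}\|\p^\beta g\|_{L^\ell}.
\end{equation}
Suppose further that $0<\tau\le1\le Y$, that $|\p^\beta g|\lesssim Y$ for $\beta\le\alpha$, and that $\|\p^\beta g\|\lesssim\tau^{-C}$ for $|\beta|\le|\alpha|+3$. Then
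\begin{equation}\label{czsup}
|\p^\alpha\cR g|\lesssim\tau^{-\kappa/2}Y .
\end{equation}
\end{lemma}

\begin{proof}
The fields $\p_0,\p_1$ have constant coefficients in $(t,x)$ and commute with $\cR$. So we may assume $\alpha_0=\alpha_1=0$ in (\ref{cz}). The operator $\cR$ is unchanged in the variable $\tilde x=\eps x$, in which
$$\p_j=\p_{\tilde x_j}+\eps(\p_jh)(\tilde x')\p_{\tilde x_1},\qquad j=2,3 .$$
These coefficients are uniformly bounded with all derivatives. Split $\cR$ smoothly at frequency one in $\tilde x$. Every derivative of the low frequency part is bounded on $L^\ell$ by Mikhlin's theorem. The high frequency part has a symbol in $S^0_{1,0}$. So do its iterated commutators with $\p_2,\p_3$, and these are bounded on $L^\ell$ \cite[Chapter VI]{St}. This proves (\ref{cz}).

For (\ref{czsup}), let $f=\p^\alpha\cR g$. H\"older's inequality and (\ref{cz}) give $\|f\|_{L^\ell}\lesssim\tau^{-2C/\ell}Y$, and Sobolev's inequality gives $|\nabla_yf|\lesssim\tau^{-C}$. Insert these in
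$$\|f\|_{L^\infty}\lesssim\|f\|_{L^\ell}^{\ell/(\ell+3)}\|\nabla_yf\|_{L^\infty}^{3/(\ell+3)}$$
with $\ell$ large in terms of $C$ and $\kappa$.
\end{proof}

Let $s(t,x_1,y')$ be the local solution of $\p_ts+(\lambda_*+s)\p_{x_1}s=0$ with initial value $s_0$.

\begin{lemma}\label{init}
At $t=0$, uniformly over frames and over data satisfying (\ref{data}),
\begin{equation}\label{conv}
\|\p^\alpha(\Ud-\cC(s))\|_{H^2}=o(1),\qquad|\alpha|\le2k-2 .
\end{equation}
Consequently $|\Ud|+\|\Ud\|\lesssim\tau_0^{1/2}$ at $t=0$, and for $1\le|\alpha|\le3K$
\begin{equation}\label{init1}
|\p^\alpha U|+\|\p^\alpha\Ud\|+\tau_0^{\kappa/2}|\p^\alpha\Pi|\lesssim\tau_0^{1/2-[\alpha]-\kappa|\alpha|}.
\end{equation}
In a sharp frame the term $\kappa|\alpha|$ may be omitted.
\end{lemma}

\begin{proof}
We claim that $\p_0^j(\Ud-\cC(s))=o(1)$ in $H^{2k-j}$ for $j\le 2k-2$. For $j=0$ this is (\ref{data}). By (\ref{oned}),
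\begin{equation}\label{oned2}
\p_0\Ud+B\p_1\Ud=\eps E-(\p_0+B\p_1)U_b .
\end{equation}
If the claim holds up to $j$, then $\p_0^j$ of the right side is $o(1)$ in $H^{2k-j-1}$, by (\ref{bg}) and (\ref{cz}). On the support of $s$ we have $U_b=U_*$, and $\cC(s)$ solves (\ref{oned2}) with $n=e_1$ and right side zero. The claim follows for $j+1$.

Next, $\tau_0^{-1/2}s$ is a fixed function of
$$t/\tau_0,\qquad\big(y_1+(c-\lambda_*)t+h(y')\big)/\tau_0^{3/2},\qquad y'/\tau_0^{1/2}.$$
On its support $h=h_0$ and $|\nabla h|\lesssim\tau_0^{1-\kappa}$. The chain rule and (\ref{frame}) give the bounds for $U$ up to order $2k-2$, and (\ref{czsup}) gives those for $\Pi$.
\end{proof}

\section{Bootstrapping and Energy Estimates}

Let $\cN=\{|\eps x|\le3\}$. For $|\eps x|\le5$ define
$$q=\lambda(U,e_1),\qquad w=\lambda(U,n)-c .$$
The function $q$ does not depend on the frame, and we use it to select one. Given $t_1<T_*$, let $x_*$ be a point where $-\p_{x_1}q(t_1,\cdot)$ attains its maximum over $\cN$. Suppose that the maximum is positive and that $|\eps x_*|\le\frac12$. The conditions
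\begin{equation}\label{norm}
T=t_1-1/\p_1q,\qquad\p_0q=0,\qquad\nabla'q=0,\qquad\nabla'^2q=0\qquad\text{at }(t_1,x_*)
\end{equation}
determine $T$, $c$ and $h_0$ continuously in terms of $(t_1,x_*)$. Indeed, $c$ is the speed of the level surface of $q$ through $x_*$, and $h_0$ has the same first and second derivatives there as the function whose graph is that surface. We use this one frame on all of $[0,t_1]$ and put
$$\tau=T-t .$$

We say that $t_1$ is \emph{good} if $x_*$ can be chosen as above so that (\ref{frame}) holds, $\tau_0/2\le T\le2\tau_0$, and for $0\le t\le t_1$
\begin{gather}
|\Ud|\le\tau_0^{1/4},\qquad|\p^\alpha(U,\Pi)|\le\tau^{1/2-[\alpha]-\kappa}\quad(1\le|\alpha|\le K),\label{boot1}\\
|\p_1w|\le\frac5{4\tau}\quad\text{on }\cN.\label{boot2}
\end{gather}
Until the proof of Theorem \ref{main}, $t_1$ is a good time and $0\le t\le t_1$. No constant depends on $t_1$.

By (B2), $B$ has a bounded inverse for $|\eps x|\ge2$. By (B1), for $|\eps x|\le5$ it has a bounded inverse on the $S$-orthogonal complement of $r$, and $Br=wr$. In that region every vector $V$ therefore differs from a multiple of $r$ by at most $C_0|BV|$. Since (\ref{oned}) and (\ref{boot1}) give $|B\p_1U|\le C_0\tau^{-1/2-\kappa}$, we obtain
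\begin{equation}\label{polar}
\begin{aligned}
|\p_1U-r\,\p_1w|&\le C_0\tau^{-1/2-\kappa}&&\text{on }\cN,\\
|\p_1U|&\le C_0\tau^{-1/2-\kappa}&&\text{for }|\eps x|\ge2 .
\end{aligned}
\end{equation}
In particular, all first derivatives of $U$ are bounded by $C_0/\tau$. Define
$$\cE(t)=1+\sum_{|\alpha|\le k}\tau^{2\omega(\alpha)}\int\langle S\p^\alpha\Ud,\p^\alpha\Ud\rangle\,dy .$$
The point of the next lemma is that the exponent does not depend on $k$.

\begin{lemma}\label{energy}
$\cE(t)\lesssim\tau^{-C_0}$.
\end{lemma}

\begin{proof}
\textit{Products.} Consider a product of nonzero order derivatives $\p^{\beta_1},\dots,\p^{\beta_j}$ of $\Ud$, $U_b$ and $n$, of total order at most $k+1$. Suppose that $\p^{\beta_1}\Ud$ is the highest derivative of $\Ud$ present and that $|\beta_1|\le k$. The other derivatives of $\Ud$ then have order at most $K$. Place the first factor in $L^2$ and the rest in $L^\infty$. By (\ref{wt}) and (\ref{boot1}),
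\begin{equation}\label{prod}
\tau^{\omega(\beta_1+\dots+\beta_j)}\|\text{product}\|\lesssim\cE^{1/2}\prod_{i\ge2}\tau^{g_i},
\end{equation}
where $g_i=\frac12+\kappa$ if the $i$th factor is $\p_1\Ud$, and $g_i=\frac12+3\kappa$ otherwise. Those terms below which contain no derivative of $\Ud$ or $\dot\Pi$ contain either $\Ud$ itself or a factor covered by (\ref{bg}). Applying this to $\Sigma(U)-\Sigma(U_b)$ and using (\ref{cz}) gives
\begin{equation}\label{pen}
\tau^{\omega(\alpha)}\|\p^\alpha\dot\Pi\|\lesssim\cE^{1/2},\qquad|\alpha|\le k .
\end{equation}
Hence (\ref{prod}) also holds when some factors are derivatives of $\dot\Pi$ or $\Pi_b$, with $\dot\Pi$ treated like $\Ud$.

Let $V=\p^\alpha\Ud$ with $|\alpha|\le k$. If $\alpha_1\ge1$, apply $\p^{\alpha-e_1}$ to (\ref{oned2}). Since $\omega(e_1)-\omega(e_0)=\frac12-2\kappa$, we find
\begin{equation}\label{BV}
\tau^{\omega(\alpha)}\|BV\|\lesssim\tau^{1/2-2\kappa}\cE^{1/2}.
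\end{equation}

\textit{The Energy Inequality.} Let $\mathcal L=\p_0-c\p_1+A(U,\nabla_x)$. By (\ref{sym}),
$$\mathcal L\Ud+(\nabla_x\dot p,0)=-A(U,\nabla_x)U_b-(\nabla_xp_b,0),\qquad\nabla_x\cdot\dot v=0 .$$
Apply $\p^\alpha$. Each commutator term is a bounded function times a product of at least two factors, with $\sum\beta_i=\alpha+e_j$ and $1\le j\le3$. We have $\omega(e_j)\le\frac32+2\kappa$. By (\ref{prod}), $\tau^{\omega(\alpha)}$ times the norm of such a term is $O(\tau^{-1+\kappa}\cE^{1/2})$, unless its only factors are $V$ and $\p_1\Ud$. Writing $A_U$ for the derivative of $A(U,n)$ in $U$, we get
\begin{gather*}
\mathcal LV+(\nabla_x\p^\alpha\dot p,0)=-\alpha_1(A_U\p_1\Ud)V+R_0+R_1,\qquad\nabla_x\cdot\p^\alpha\dot v=R_2,\\
|R_0|\le C_0\tau^{-1}|V|,\qquad\tau^{\omega(\alpha)}(\|R_1\|+\|R_2\|)\lesssim\tau^{-1+\kappa}\cE^{1/2}.
\end{gather*}
Pair this with $2\tau^{2\omega(\alpha)}SV$ and integrate by parts. The derivatives of $S$ and $SA$ are bounded by $C_0/\tau$. The pressure contributes at most $2\tau^{2\omega(\alpha)}\|\p^\alpha\dot p\|\,\|R_2\|\lesssim\tau^{-1+\kappa}\cE$.

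It remains to treat the term with the large factor $\alpha_1$. By (\ref{polar}) we may restrict it to $\cN$ and replace $\p_1\Ud$ by $r\,\p_1w$, with an error $O(\tau^{-1/2-\kappa}\cE)$. Differentiate $Mr=\lambda r$ in the direction $r$ and pair with $Sr$. Since $P_nr=r$, this gives $\langle S(A_Ur)r,r\rangle=\langle Sr,r\rangle$. Therefore
$$\langle S(A_Ur)V,V\rangle=\langle SV,V\rangle+O(|V|\,|BV|)\quad\text{on }\cN .$$
By (\ref{boot2}) and (\ref{BV}) the term contributes at most
$$\frac{5\alpha_1}{2\tau}\,\tau^{2\omega(\alpha)}\int\langle SV,V\rangle+C\tau^{-1/2-2\kappa}\cE .$$
The first part is absorbed by the derivative of the weight, because $2\omega(\alpha)\ge3\alpha_1$. Summing over $\alpha$,
$$\cE'\le(C_0\tau^{-1}+C\tau^{-1+\kappa})\cE .$$
Lemma \ref{init} gives $\cE(0)\lesssim1$, and Gronwall's inequality completes the proof.
\end{proof}

\begin{lemma}\label{interp}
Let $\theta=1/100$. If $K$ is large in terms of $m$, and $\kappa$ is small, then
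\begin{equation}\label{extra}
|\p^\alpha(U,\Pi)|\lesssim\tau^{1/2-[\alpha]-\theta},\qquad1\le|\alpha|\le K+m+3 .
\end{equation}
\end{lemma}

\begin{proof}
Take $4k\kappa\le1$. By Lemma \ref{energy}, (\ref{pen}) and Sobolev's inequality,
$$|\p^\alpha(U,\Pi)|\lesssim\tau^{1/2-[\alpha]-C_0},\qquad 1\le|\alpha|\le k-2 .$$
Fix $(t,y)$, freeze $\tau=\tau(t)$, and let $|\beta|=K$. Consider $g=\tau^{[\beta]-1/2}\p^\beta(U,\Pi)$ on the product of $[t-\tau,t]$ and a box about $y$ with sides $\tau^{3/2},\tau^{1/2},\tau^{1/2}$. Rescale this set to the unit cube. If $t<\tau$, then $\tau$ is comparable to $\tau_0$, and we extend $g$ to negative times by its Taylor polynomial in time of degree $K-2$. By (\ref{boot1}) and (\ref{init1}),
$$\|g\|_{C^0}\lesssim\tau^{-2k\kappa},\qquad\|g\|_{C^{K-2}}\lesssim\tau^{-C_0}.$$
Interpolation gives $\|g\|_{C^{m+3}}\lesssim\tau^{-2k\kappa-C_0(m+3)/(K-2)}$. Choose $K$ and then $\kappa$ so that this is at most $\tau^{-\theta}$.
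\end{proof}

\section{Transversal Waves}

Near a point $x^0$ we introduce variables $z$ of one of two kinds. If $|\eps x^0|\ge2$, we may take $z=U$. If $|\eps x^0|\le4$, we may take Riemann invariants. These are smooth functions $z(U,n)\in\R^{11}$, defined near $(U_b(x^0),e_1)$, such that $z_Ur=0$ and $U\mapsto(\lambda,z)$ is a diffeomorphism. They exist because $\lambda_Ur=1$. By compactness, finitely many choices suffice, and by (\ref{boot1}) the choice for $x^0$ is valid on $[0,t_1]\times\{|x-x^0|\le1\}$. In both cases (\ref{oned}) gives
\begin{equation}\label{zeq}
\p_0z+B_z\p_1z=\eps z_UE,
\end{equation}
where $B_z(U,n)$ is defined by $B_zz_U=z_UB$. This matrix is conjugate either to $B$ or to its restriction to the complement of $r$. It has a bounded inverse and a smooth positive symmetrizer.

\begin{lemma}\label{trans}
For either kind of variable,
\begin{align}
|\p^\alpha z|&\lesssim1+\tau^{3/4-[\alpha]},&&1\le|\alpha|\le K+1,\label{z1}\\
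|\p^\alpha\p_1z|&\lesssim\tau^{-1/4-[\alpha]},&&|\alpha|\le K.\label{z2}
\end{align}
For $|\eps x|\le4$ the function $w$ satisfies
\begin{equation}\label{burgers}
\p_0w+w\p_1w=f,\qquad|\p^\alpha f|\lesssim\tau^{-1/4-[\alpha]}\quad(|\alpha|\le K).
\end{equation}
\end{lemma}

\begin{proof}
Smooth functions of $(U,n)$ also satisfy (\ref{extra}), since each additional factor in the chain rule gains $\tau^{1/2-\theta}$. Hence $|\p^\gamma E|\lesssim\tau^{-[\gamma]-\theta}$ for $|\gamma|\le K+m+2$. In the same range, solving (\ref{zeq}) for $\p_1z$ gives
\begin{equation}\label{z3}
|\p^\gamma\p_1z|\lesssim\tau^{-1/2-[\gamma]-\theta}.
\end{equation}
Let $|\alpha|\le K+1$, $\gamma=\alpha+me_0$ and $V=\p^\gamma z$. Every term in the commutator of $\p^\gamma$ with $B_z\p_1$ contains a factor of the type (\ref{z3}), so
$$|\p_0V+B_z\p_1V|\lesssim\tau^{-[\gamma]-2\theta}.$$
At $t=0$ all derivatives of $z$ that occur here are $O(1)$. This follows from (\ref{conv}), since $z(U_*+\cC(s),e_1)$ is constant for the Riemann invariants, and since $s=0$ near the points where we take $z=U$.

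Fix $y$, and apply the one dimensional energy inequality on the intervals $I(t)=[y_1-C_0\tau,y_1+C_0\tau]$ with $y'$ held fixed. For $C_0$ large the boundary terms have a favorable sign. The derivatives of the coefficients are at most $C_0/\tau$. With $\tau'=T-t'$ we obtain
$$\|V(t)\|_{L^2(I(t))}\lesssim\tau^{-C_0}+\int_0^t\Big(\frac{\tau'}\tau\Big)^{C_0}\tau'^{\,1/2-[\gamma]-2\theta}\,dt'\lesssim\tau^{3/2-[\gamma]-2\theta},$$
provided that $m\ge C_0+2$. This fixes $m$. Averaging over an interval of length $\tau^{4/3}$ and using (\ref{z3}),
$$|V(t,y)|\lesssim\tau^{-2/3}\|V\|_{L^2(I(t))}+\tau^{4/3}\sup_{I(t)}|\p_1V|\lesssim\tau^{5/6-[\gamma]-2\theta}.$$
Now integrate $m$ times in $t$ at fixed $y$. None of the exponents is an integer, so $|\p^\alpha z|\lesssim1+\tau^{5/6-[\alpha]-2\theta}$. This proves (\ref{z1}), and solving (\ref{zeq}) for $\p_1z$ once more gives (\ref{z2}).

Finally, (\ref{oned}) gives $f=\lambda_U\big(\eps E-(B-w)\p_1U\big)$. The difference $\p_1U-r\,\p_1w$ is linear in $\p_1z$ with smooth coefficients, and $(B-w)r=0$. So (\ref{burgers}) follows from (\ref{z2}).
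\end{proof}

\section{Formation of the Shock}

The force in (\ref{burgers}) is smaller by $\tau^{1/4}$ than the expected size of $\p_0w$. This gain removes the loss $\tau^{-\kappa}$ in the bootstrap assumption.

\begin{lemma}\label{close}
Let $t_1$ be good and put $\delta=\tau_0^{1/8}$. Then the frame is sharp, $|T/\tau_0-1|\le2\delta$, and $|\eps x_*|\lesssim\tau_0^{1/2}$. The point $x_*$ is the only maximum point of $-\p_1q(t_1,\cdot)$ on $\cN$. For $0\le t\le t_1$ and $1\le|\alpha|\le K$,
\begin{gather}
1-\delta\le\tau\max_{\cN}|\p_1w|\le1+\delta,\label{c1}\\
|\Ud|\lesssim\tau_0^{1/2},\qquad|\p^\alpha U|+\tau^{\kappa/2}|\p^\alpha\Pi|\lesssim\tau^{1/2-[\alpha]}.\label{c2}
\end{gather}
\end{lemma}

\begin{proof}
\textit{The Riccati Equation.} Put $\rho=-\tau\p_1w$ on $\cN$. By (\ref{polar}), $|\rho|\lesssim\tau^{1/2-\kappa}$ where $|\eps x|\ge2$. The characteristics of (\ref{burgers}) through the other points stay in $\cN$ on $[0,t_1]$, and along them
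$$\tau\frac{d\rho}{dt}=\rho^2-\rho+O(\tau^{1/4}).$$
Thus $\rho$ can cross the levels $1+\delta$ and $-1$ only upward, and the levels $1-\delta$ and $\frac12$ only downward.

At time $t_1$ we have $|\p_1w-\p_1q|\lesssim\eps/\tau$. So (\ref{norm}) gives $\rho\le1+O(\eps)$ on $\cN$, and $\rho=1+O(\eps)$ at $x_*$. At time $0$, (\ref{prof}) and (\ref{conv}) give $\rho>-1$ and $\max\rho=T/\tau_0+o(1)$. It follows that $-1\le\rho\le1+\delta$ everywhere, and that $\rho\ge1-\delta$ on the characteristic through $(t_1,x_*)$. This proves (\ref{c1}) and the bound for $T$.

Where $\rho\le\frac12$ we have $\tau\,d|\rho|/dt\le-\frac12|\rho|+C\tau^{1/4}$. Hence, on any arc of a characteristic along which $\rho\le\frac12$,
\begin{equation}\label{integ}
\int|\p_1w|\,dt\lesssim1 .
\end{equation}

\vspace{.1in}\noindent\textit{Interior Estimate.} Let $\Omega(t)$ be the compact subset of $\cN$ on which $\rho\ge\frac12$. Near each of its points we use $\xi=(w,y')$ as coordinates. Write $y_1=\varphi(t,\xi)$, let $D$ denote derivatives in $\xi$, and put $G=-D_w\varphi=\tau/\rho$. Then $\Omega(t)$ is described by $G\le2\tau$, and $G\ge\tau/2$ there. We have
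$$\varphi_t=w+fG,\qquad D_w=-G\p_1,\qquad D_j=\p_j+G(\p_jw)\p_1\quad(j=2,3).$$
By (\ref{boot1}) and (\ref{burgers}), each application of $D$ to $fG$ costs at most $\tau^{-1/2-2\kappa}$. Therefore
\begin{equation}\label{hod}
|D^\beta(\varphi_t-w)|\lesssim\tau^{5/8-|\beta|/2},\qquad|\beta|\le3 .
\end{equation}
In particular $G_t=-1+O(\delta)$, so $G-2\tau$ increases strictly along the curves $\xi=\text{const}$. These are the integral curves of $\p_0+(w+fG)\p_1$. The one through a point of $\Omega(t)$ can thus be followed back to $t=0$ without leaving $\Omega$.

By (\ref{prof}) and (\ref{conv}), $\Omega(0)$ lies in $\{G_0\le3\tau_0\}$. There $\xi$ is one-to-one, and with $u=w+c-\lambda_*$,
\begin{equation}\label{phi0}
\varphi(0,\xi)=-(\tau_0+|y'|^2)u-\tfrac13u^3-h_0(y')+o(1)\quad\text{in }C^3 .
\end{equation}
Hence $\xi$ is one-to-one on every $\Omega(t)$. We identify these sets with their images, which decrease with $t$. Integrating (\ref{hod}) from $t=0$ gives
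\begin{equation}\label{third}
|D^3\varphi|\lesssim1,\qquad D^2G=2I+O(\delta)\qquad\text{on }\Omega(t).
\end{equation}

Each $\Omega(t)$ is convex. For $t=0$ this follows from (\ref{phi0}). Given two points of $\Omega(t)$, let $t'\le t$ be the last time at which the segment between them lies in $\Omega(t')$. If $t'<t$, then $G<2\tau$ at both ends at time $t'$, and by (\ref{third}) on the whole segment. The segment then remains in $\Omega$ a little longer, a contradiction.

Since $0<G\le2\tau$ and $D^2G\ge I$, the diameter of $\Omega(t)$ is $O(\tau^{1/2})$. Next, move from a point of $\Omega(t)$ a distance $|DG|/3$ in the direction $-DG$. Since $D^2G\le3I$, the function $G$ decreases along the way, so we stay in $\Omega(t)$, and it drops by at least $|DG|^2/6$. Thus
\begin{equation}\label{DG}
|DG|\lesssim\tau^{1/2}\qquad\text{on }\Omega(t).
\end{equation}

We now use the normalization. Let $\xi_*\in\Omega(t_1)$ correspond to $x_*$. The function $w+c$ is a smooth function of $(q,z,n)$. So (\ref{norm}) and (\ref{z1}) give, at $(t_1,x_*)$,
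$$|\nabla'w|\lesssim1,\qquad|\p_0w|+|\nabla'^2w|\lesssim\tau^{-1/4},\qquad|w|=G|f-\p_0w|\lesssim\tau^{3/4}.$$
Differentiating $\varphi(t,w,y')=y_1$ we find, for $i,j\in\{2,3\}$,
\begin{align*}
D_j\varphi&=G\,\p_jw,\\
D_iD_j\varphi&=G\,\p_i\p_jw+D_iG\,\p_jw+D_jG\,\p_iw+D_wG\,\p_iw\,\p_jw .
\end{align*}
At $(t_1,\xi_*)$ these are $O(\tau)$ and $O(\tau^{1/2})$ respectively. Integrating (\ref{hod}) backward gives the same bounds at $(t,\xi_*)$ for all $t\le t_1$. Combining this with (\ref{third}), (\ref{DG}) and Taylor's formula on the convex set $\Omega(t)$, we conclude that
\begin{equation}\label{core}
|w|\lesssim\tau^{1/2},\qquad|D^\beta\varphi|\lesssim\tau^{(3-|\beta|)/2}\quad(1\le|\beta|\le3)\qquad\text{on }\Omega(t).
\end{equation}

On $\Omega(0)$ we have $|u|+|y'|\lesssim\tau_0^{1/2}$. Comparing (\ref{core}) with (\ref{phi0}) therefore shows that the frame is sharp. Along the curve $\xi=\xi_*$, $y'$ is fixed and $x_1$ moves with bounded speed, so $|\eps x_*|\lesssim\tau_0^{1/2}$. Finally, $\p_1=-G^{-1}D_w$ and $\p_j=D_j+G^{-1}(D_j\varphi)D_w$. Hence (\ref{core}) gives
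\begin{equation}\label{wsharp}
|\p^\alpha w|\lesssim\tau^{1/2-[\alpha]}
\end{equation}
on $\Omega(t)$ for $|\alpha|\le3$ and $\alpha_0=0$. Equation (\ref{burgers}) removes the restriction on $\alpha_0$.

\vspace{.1in}\noindent\textit{Exterior Estimate and Higher Derivatives.} We prove (\ref{wsharp}) for $|\eps x|\le2$ and $1\le|\alpha|\le K$, working on one characteristic at a time. It holds at $t=0$ by Lemma \ref{init}, since the frame is sharp, and it holds for $\alpha=e_1$ by (\ref{c1}). For other $\alpha$, the function $Y=\p^\alpha w$ satisfies
$$\frac{dY}{dt}+(\alpha_1+1)(\p_1w)Y=\p^\alpha f-\sum_{\substack{\beta\le\alpha\\ \beta\ne0,\,e_1,\,\alpha}}\binom\alpha\beta\p^\beta w\,\p_1\p^{\alpha-\beta}w .$$
Use induction on $|\alpha|$ and, for fixed $|\alpha|$, downward induction on $\alpha_1$. The right side is then $O(\tau^{-1/2-[\alpha]})$. If $[\alpha]=\frac12$ the sum is empty and the right side is $O(\tau^{-3/4})$. In every case the time integral of its absolute value is $O(\tau^{1/2-[\alpha]})$.

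If $|\alpha|\le3$, follow the characteristic back until it meets $\Omega$ or $t=0$. There (\ref{wsharp}) is known, and (\ref{integ}) propagates it. If $|\alpha|\ge4$, integrate from $t=0$. The integrating factor between the times $t'$ and $t$ is at most $(\tau'/\tau)^{(\alpha_1+1)(1+\delta)}$. For small $\tau_0$,
$$[\alpha]-\tfrac12\ge\alpha_1+\tfrac32\ge(\alpha_1+1)(1+\delta)+\tfrac14,$$
and (\ref{wsharp}) follows again.

For $|\eps x|\le2$, $U$ is a smooth function of $(w+c,z,n)$, and elsewhere we may take $z=U$. So (\ref{wsharp}) and (\ref{z1}) give the bound for $\p^\alpha U$ in (\ref{c2}). Integrating $\p_0\Ud$ gives the bound for $\Ud$. The bound for $\Pi$ follows from (\ref{czsup}) and Lemma \ref{energy}.

\vspace{.1in}\noindent\textit{Uniqueness of $x_*$.} Every maximum point lies in $\Omega(t_1)$ and minimizes $-1/\p_1q$ there. Since $q-c-w=\lambda(U,e_1)-\lambda(U,n)$, (\ref{c2}) gives $|\p^\alpha(q-w)|\lesssim\eps\tau^{1/2-[\alpha]}$ for $1\le|\alpha|\le3$. Thus
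$$-1/\p_1q=G(1+e),\qquad|D^\beta e|\lesssim\eps\tau^{-|\beta|/2}\quad(|\beta|\le2).$$
By (\ref{third}) and (\ref{DG}) this function is strictly convex on the convex set $\Omega(t_1)$. It has only one minimum point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $U_0$ be admissible and satisfy (\ref{data}). We first check that $t_1=0$ is good. The function $-\p_{x_1}s_0$ attains its maximum $1/\tau_0$ only at the origin, and near that point the level surface of $s_0$ is the plane $x_1=0$. Apply (\ref{conv}) in the frame $(\lambda_*,0)$. It shows that (\ref{norm}) yields $T=\tau_0+o(1)$, $c=\lambda_*+o(1)$ and $h_0=o(1)$. This frame is sharp, and Lemma \ref{init} gives (\ref{boot1}) and (\ref{boot2}).

The good times form a closed subset of $[0,T_*)$, as one sees by passing to a convergent subsequence of maximum points. Suppose $t_1$ is good. For small $\tau_0$, Lemma \ref{close} improves every inequality in the definition by a fixed factor. Since the maximum point at $t_1$ is unique, the maximum points at nearby times are close to it, and so are the corresponding $T$, $c$, $h_0$. The quantities in (\ref{boot1}) and (\ref{boot2}) depend continuously on time and on the frame, uniformly in $x$. Times slightly larger than $t_1$ are therefore good. Hence every $t_1<T_*$ is good, and $T_*\le2\tau_0$.

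By (\ref{boot1}), $F$ stays in a compact subset of $\mathcal O$, so $\nabla_xU$ is unbounded as $t\to T_*$. Since $|\nabla_xU|\le C_0/\tau$, there is a sequence $t_1\to T_*$ along which $T\to T_*$. At a point where $|\p_1w|\ge1/(2\tau)$, (\ref{polar}) and (\ref{boot1}) give
$$\curl v=(n\wedge r^v)\,\p_1w+O(\tau^{-1/2-\kappa}).$$
Here $r^v$, the velocity component of $r$, is orthogonal to $n$ and bounded away from zero. Fixing $t$ and passing to the limit along the sequence proves (\ref{m2}).

Let two points be a distance $l\le T^{3/2}$ apart. If $\tau\ge l^{2/3}$, the values of $U$ at these points differ by at most $C_0l/\tau\le C_0l^{1/3}$. Otherwise move both points back along $\p_0$ to the time at which $\tau=l^{2/3}$. Their distance does not change, and by (\ref{c2}) each value changes by $O(l^{1/3})$. This proves the H\"older bound in (\ref{m1}). The $L^\infty$ bound holds if $d$ and then $\tau_0$ are small.

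Condition (\ref{data}) is open in $H^{2k}$, and Lemma \ref{exist} supplies a compactly supported datum. The equations are invariant under $U(t,x)\mapsto U(\Lambda t,\Lambda x)$. Taking $\Lambda$ large makes the support and the lifespan as small as required.
\end{proof}

\section{Mooney--Rivlin Materials}

In an axisymmetric motion of a Mooney--Rivlin material the shear speed depends on the displacement, through the hoop stretch. This gives the equations the structure of the variational wave equation, whose cusp singularities were found by Glassey, Hunter and Zheng \cite{GHZ}. We resolve the cusp by a characteristic change of variables, in the spirit of \cite{A,BZ}. A quadratic nonlinearity of this origin is known from the formal theory of shear wave beams \cite{WHIZ}. The notation of sections 5--9 is no longer in force.

\begin{proof}[Proof of Theorem \ref{second}]
\textit{Reduction.} Consider an axisymmetric motion without swirl, given in cylindrical coordinates by $(R,Z)\mapsto x=(r,z)$. Let $D=(\p_R,\p_Z)$ and $\varrho=r/R$. Incompressibility reads $\varrho\det Dx=1$, and then $I_1=|Dx|^2+\varrho^2$ and $I_2=\varrho^2|Dx|^2+\varrho^{-2}$. Up to a constant,
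$$W=\tfrac12c^2|Dx|^2+V(\varrho),\qquad c^2=a+b\varrho^2,\qquad V=\tfrac12(a\varrho^2+b\varrho^{-2}).$$
The equations of motion are the Euler--Lagrange equations for the measure $R\,dR\,dZ\,dt$:
\begin{equation}\label{axi}
x_{tt}-R^{-1}D\cdot(Rc^2Dx)+R^{-1}\big(b\varrho|Dx|^2+V'\big)e_1+\nabla_xp=0 .
\end{equation}
We place the singularity at $t=0$, $R=1$, $Z=0$.

\vspace{.1in}\noindent\textit{Characteristic Coordinates.} Substitute $Z=\varphi(t,y,R)$, where
\begin{equation}\label{eik}
\varphi_t^2=c^2(1+\varphi_R^2).
\end{equation}
Subscripts now denote derivatives in $(t,y,R)$, and $\p=(\p_t,\p_R)$. Put
$$J=\varphi_y,\qquad L=\varphi_t\p_t-c^2\varphi_R\p_R,\qquad\Lambda=b\varrho(1+\varphi_R^2)/R,$$
and $(\xi_1,\xi_2)^\perp=(-\xi_2,\xi_1)$. By the chain rule and (\ref{eik}), $RJ$ times the first two terms of (\ref{axi}) equals
$$\p_t\big(R(Jx_t-\varphi_tx_y)\big)-\p_R\big(Rc^2(Jx_R-\varphi_Rx_y)\big)-\p_y(RLx).$$
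Also,
\begin{gather*}
J|Dx|^2=(1+\varphi_R^2)|x_y|^2/J-2\varphi_R\,x_y\cdot x_R+J|x_R|^2,\\
J\nabla_xp=\varrho(p_yx_R^\perp-p_Rx_y^\perp),
\end{gather*}
and the constraint becomes $\varrho\,x_R^\perp\cdot x_y=J$. We satisfy the constraint by introducing unknowns $g,\mu$ with
\begin{equation}\label{g1}
\varphi_y=g^2,\qquad x_y=gm,\qquad m=\mu x_R+\frac{g}{\varrho|x_R|^2}x_R^\perp .
\end{equation}
The $y$ derivative of $\varphi_t^2-c^2(1+\varphi_R^2)$ is then $2g(2Lg-\Lambda m_1)$. So (\ref{eik}) holds provided that it holds on $y=0$ and
\begin{equation}\label{g2}
2Lg=\Lambda m_1 .
\end{equation}
Since $|m|^2e_1-m_1m=-m_2m^\perp$, equation (\ref{axi}) multiplied by $J$ takes the form
\begin{equation}\label{axi2}
-2gLm-\Lambda m_2m^\perp+\varrho p_yx_R^\perp+g\mathcal G=0 .
\end{equation}
Here $\mathcal G$ is affine in $\p^2x,\p^2\varphi,\p g,p_R$, with coefficients analytic in $R,x,\p x,\p\varphi,g,\mu$. The essential point is that $m^\perp\cdot x_R=-g/\varrho$, so the component of (\ref{axi2}) along $x_R$ is divisible by $g$. It is therefore enough to solve
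\begin{equation}\label{g3}
\begin{aligned}
2x_R\cdot Lm&=\Lambda m_2/\varrho+x_R\cdot\mathcal G,\\
\varrho|x_R|^2p_y&=x_R^\perp\cdot(2gLm+\Lambda m_2m^\perp-g\mathcal G).
\end{aligned}
\end{equation}
None of (\ref{g1}), (\ref{g2}), (\ref{g3}) is singular at $g=0$. Recalling that $c_0^2=a+b$, we prescribe
\begin{align*}
x=(R,c_0t),\quad\varphi=c_0t,\quad p=0\qquad&\text{on }y=0,\\
g=y^2+(R-1)^2,\quad\mu=-2c_0/b\qquad&\text{on }t=0 .
\end{align*}
These data satisfy (\ref{eik}) on $y=0$.

\vspace{.1in}\noindent\textit{The Goursat Problem.} Let $\mathbf u=(x,\p x,\varphi,\p\varphi,p)$ and $\mathbf v=(g,\mu)$. The equations for $\p x$ and $\p\varphi$ are obtained by differentiating (\ref{g1}). Since $\varphi_t\ne0$ and $x_R\ne0$, we can solve (\ref{g2}) and the first equation of (\ref{g3}) for $\mathbf v_t$. The system then expresses $\mathbf u_y$ and $\mathbf v_t$ as affine functions of $\mathbf u_t,\mathbf u_R,\mathbf v_R$, with analytic coefficients. Subtract the data, so that $\mathbf u=0$ on $y=0$ and $\mathbf v=0$ on $t=0$.

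The Taylor coefficients at $(t,y,R)=(0,0,1)$ are determined recursively. One orders them by total degree, then by degree in $y$, then takes $\mathbf u$ before $\mathbf v$, and finally orders by degree in $t$. Each is a polynomial with nonnegative coefficients in the Taylor coefficients of the system. Replace $(t,y,\mathbf u)$ by $(\epsilon t,\epsilon^2y,\epsilon\mathbf u)$. Every term on the right acquires a factor $\epsilon$. Each component of the formal solution is then majorized by $Y(t+y+R-1)$, where
$$Y'(s)=\frac{C\epsilon\,(1+Y'(s))}{1-C(s+Y(s))},\qquad Y(0)=0,$$
and $C$ is independent of $\epsilon\le1$. This equation reads $Y'=C\epsilon/(1-C\epsilon-C(s+Y))$. For $C\epsilon<1$ it has an analytic solution with nonnegative coefficients, so the formal solution converges. The components of $\mathbf u$ which stand for $\p x$ and $\p\varphi$ agree with these derivatives, because the differences are independent of $y$ and vanish on $y=0$.

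\vspace{.1in}\noindent\textit{The Singularity.} At $(0,0,1)$ we have $m=(-2c_0/b,0)$, $\Lambda=b$ and $L=c_0\p_t$. So (\ref{g2}) gives $g_t=-1$ there. Near that point, for $t\le0$, $g$ is therefore comparable to
$$|t|+y^2+(R-1)^2 .$$
Since $\varphi_y=g^2$, the map $(t,y,R)\mapsto(t,Z,R)$ is a homeomorphism between neighborhoods of $(0,0,1)$ in $\{t\le0\}$. Its inverse is analytic except at that point. We obtain a solution of (\ref{axi}) for $(R-1)^2+Z^2\le d^2$ and $-T_*\le t<0$, where $d$ is small and $c_0T_*<d$.

The motion is one-to-one. Indeed, $r_R$ is close to one, so $(r,y)$ are coordinates, and at fixed $r$ the derivative of $z$ in $y$ is $g^2/(\varrho r_R)>0$. The meridional columns of $F$ are $x_R-\varphi_Rm/g$ and $m/g$, and the velocity is $x_t-\varphi_tm/g$. Since $m\neq0$, both $|F|$ and $|v|$ are comparable to $1/g$. The maximum of $1/g$ is comparable to $1/|t|$, because the point $y=0$, $R=1$ lies in the disc. Rotating the disc about the axis and translating time by $T_*$ completes the proof.
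\end{proof}

\small
\begin{thebibliography}{99}
\bibitem{A} S. Alinhac, \emph{Blowup of small data solutions for a quasilinear wave equation in two space dimensions}, Ann. of Math. 149 (1999).
\bibitem{ACY} X. An, H. Chen, and S. Yin, \emph{Low regularity ill-posedness for elastic waves driven by shock formation}, arXiv:2003.03195.
\bibitem{BH} Ph. Boulanger and M. Hayes, \emph{Finite-amplitude waves in deformed Mooney--Rivlin materials}, Quart. J. Mech. Appl. Math. 45 (1992).
\bibitem{BZ} A. Bressan and Y. Zheng, \emph{Conservative solutions to a nonlinear variational wave equation}, Comm. Math. Phys. 266 (2006).
\bibitem{BSV} T. Buckmaster, S. Shkoller, and V. Vicol, \emph{Formation of point shocks for 3D compressible Euler}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{CLLM} Y. Cai, Z. Lei, F. Lin, and N. Masmoudi, \emph{Vanishing viscosity limit for incompressible viscoelasticity in two dimensions}, Comm. Pure Appl. Math. 72 (2019).
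\bibitem{Cat} S. Catheline, J.-L. Gennisson, M. Tanter, and M. Fink, \emph{Observation of shock transverse waves in elastic media}, Phys. Rev. Lett. 91 (2003).
\bibitem{C} D. Christodoulou, \emph{The formation of shocks in 3-dimensional fluids}, European Mathematical Society, 2007.
\bibitem{CK} D. Christodoulou and S. Klainerman, \emph{The global nonlinear stability of the Minkowski space}, Princeton University Press, 1993.
\bibitem{Chu} B.-T. Chu, \emph{Finite amplitude waves in incompressible perfectly elastic materials}, J. Mech. Phys. Solids 12 (1964).
\bibitem{Col} W. D. Collins, \emph{One-dimensional non-linear wave propagation in incompressible elastic materials}, Quart. J. Mech. Appl. Math. 19 (1966).
\bibitem{CGM} C. Collot, T.-E. Ghoul, and N. Masmoudi, \emph{Singularity formation for Burgers' equation with transverse viscosity}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{E} D. G. Ebin, \emph{Global solutions of the equations of elastodynamics of incompressible neo-Hookean materials}, Proc. Nat. Acad. Sci. U.S.A. 90 (1993).
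\bibitem{GHZ} R. T. Glassey, J. K. Hunter, and Y. Zheng, \emph{Singularities of a variational wave equation}, J. Differential Equations 129 (1996).
\bibitem{J1} F. John, \emph{Formation of singularities in one-dimensional nonlinear wave propagation}, Comm. Pure Appl. Math. 27 (1974).
\bibitem{J2} F. John, \emph{Formation of singularities in elastic waves}, Lecture Notes in Phys. 195, Springer, 1984.
\bibitem{JKS} B. Jonov, P. Kessenich, and T. C. Sideris, \emph{Global existence of small displacement solutions for Hookean incompressible viscoelasticity in 3D}, arXiv:2106.16071.
\bibitem{K} P. Kessenich, \emph{Global existence with small initial data for three-dimensional incompressible isotropic viscoelastic materials}, arXiv:0903.2824.
\bibitem{KWYY} S. Klainerman, Q. Wang, S. Yang, and P. Yu, \emph{Inevitable shock formation for 3-D compressible Euler flows}, arXiv:2608.09843.
\bibitem{L} Z. Lei, \emph{Global well-posedness of incompressible elastodynamics in two dimensions}, Comm. Pure Appl. Math. 69 (2016).
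\bibitem{LS} J. Luk and J. Speck, \emph{Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity}, Invent. Math. 214 (2018).
\bibitem{M} A. Majda, \emph{Compressible fluid flow and systems of conservation laws in several space variables}, Springer, 1984.
\bibitem{OP} S.-J. Oh and F. Pasqualotto, \emph{Gradient blow-up for dispersive and dissipative perturbations of the Burgers equation}, Arch. Ration. Mech. Anal. 248 (2024).
\bibitem{Sch} S. Schochet, \emph{The incompressible limit in nonlinear elasticity}, Comm. Math. Phys. 102 (1985).
\bibitem{SH} N. H. Scott and M. Hayes, \emph{Constant amplitude acceleration waves in a prestrained incompressible isotropic elastic solid}, Math. Mech. Solids 2 (1997), 291--295.
\bibitem{ST1} T. C. Sideris and B. Thomases, \emph{Global existence for three-dimensional incompressible isotropic elastodynamics via the incompressible limit}, Comm. Pure Appl. Math. 58 (2005).
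\bibitem{ST2} T. C. Sideris and B. Thomases, \emph{Global existence for three-dimensional incompressible isotropic elastodynamics}, Comm. Pure Appl. Math. 60 (2007).
\bibitem{St} E. M. Stein, \emph{Harmonic analysis}, Princeton University Press, 1993.
\bibitem{TZ} A. S. Tahvildar-Zadeh, \emph{Relativistic and nonrelativistic elastodynamics with small shear strains}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 69 (1998).
\bibitem{W} X. Wang, \emph{Global existence for the 2D incompressible isotropic elastodynamics for small initial data}, Ann. Henri Poincar\'e 18 (2017).
\bibitem{WHIZ} M. S. Wochner, M. F. Hamilton, Y. A. Ilinskii, and E. A. Zabolotskaya, \emph{Cubic nonlinearity in shear wave beams with different polarizations}, J. Acoust. Soc. Am. 123 (2008).
\bibitem{Y} R. Yang, \emph{Shock formation of the Burgers--Hilbert equation}, SIAM J. Math. Anal. 53 (2021).
\bibitem{ZZ} Z. Zhang and Y. Zhou, \emph{Global well-posedness for incompressible Hookean elastodynamics in the critical Besov spaces}, arXiv:2407.19238.
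\end{thebibliography}

\end{document}
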